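\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Res}{\operatorname*{Res}}

\title{The KW Equations and the Stokes Coefficients of Seifert Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Stokes coefficients of Chern--Simons theory on a three-manifold $Y$ are expected to count solutions of the Kapustin--Witten equations on $\R\times Y$. We carry out this count, measuring each moduli space by its Euler characteristic, when $Y$ is a rational homology sphere Seifert fibered over $S^2$ and the solutions run from a rigid irreducible flat connection $\alpha$ to the trivial one. If $\alpha$ is unitary, the Euler characteristic equals the Stokes coefficient at every instanton number. This accounts for the whole Stokes jump of the trivial connection on a spherical space form. In particular, the false theta functions of Lawrence and Zagier are the generating functions for the Euler characteristics of instanton moduli spaces of the Poincar\'e sphere. If $\alpha$ is not unitary, the equality fails for every Stokes coefficient after the first. The proof combines a Weitzenb\"ock formula with a description of the solutions as framed Higgs bundles on a ruled surface.
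\end{abstract}

\section{Introduction}

In \cite{W}, Witten proposed that the Stokes phenomenon of Chern--Simons theory on a closed oriented three-manifold $Y$ is governed by the Kapustin--Witten (KW) equations \cite{KW} on $\R\times Y$. The unknowns are an $\SU(2)$ connection $A$ and an adjoint-valued $1$-form $\phi$. The equations depend on a parameter $t$ and describe the gradient flow of the real part of a complex multiple of the Chern--Simons functional of $A+i\phi$. When the critical values of that functional are real, as they are for Seifert manifolds, the relevant case is $t=0$:
\begin{equation}\label{KW}
(F_A-\phi\wedge\phi)^+=0,\qquad (d_A\phi)^-=0,\qquad d_A^*\phi=0 .
\end{equation}
The solutions with $\phi=0$ are the instantons of Floer theory.

The prediction runs as follows. The perturbative series at the trivial connection, or Ohtsuki series, diverges in general. Its Borel sum jumps across a ray by a sum of terms $S\,q^kZ_\alpha$, where $Z_\alpha$ is the contribution of another flat connection $\alpha$, $k$ is a difference of Chern--Simons values, and $S$ is an integer. This Stokes coefficient should be an algebraic count of the moduli space $\cM_k(\alpha)$ of solutions with instanton number $k$ which join $\alpha$ to the trivial connection \cite{W,GMP,GP}.

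These moduli spaces are usually noncompact and of positive dimension, even after dividing by translations. Moreover the critical values lie on one line, so that the Picard--Lefschetz reasoning applies literally only to the nearest of them \cite[\S2.1]{GP}. There is nevertheless a standard candidate for the count. Multiplication by $i$ formally exchanges the kernel and cokernel of the linearized flow, which leads, as in the work of Vafa and Witten \cite{VW}, to the Euler characteristic. The problem is then to decide whether
\begin{equation}\label{question}
S=\chi(\cM_k(\alpha)).
\end{equation}

We settle this for every rigid irreducible $\alpha$ on every rational homology sphere which is Seifert fibered over $S^2$. This includes all irreducible flat connections on all Brieskorn spheres $\Sigma(p_1,p_2,p_3)$. The answer, Theorem~\ref{main}, has two parts. If $\alpha$ is unitary, then \eqref{question} holds for all $k$, with signs, once the one overall sign of $Z_\alpha$ has been fixed. For example, for the two irreducible flat connections on the Poincar\'e sphere,
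\begin{equation}\label{LZ}
\begin{aligned}
\sum_k\chi(\cM_k(\alpha_1))\,q^k&=q^{1/120}\,(1+q+q^3+q^7-q^8-q^{14}-q^{20}-q^{29}+\cdots),\\
\sum_k\chi(\cM_k(\alpha_2))\,q^k&=q^{49/120}\,(1+q+q^2+q^4-q^{11}-q^{15}-q^{18}-q^{23}+\cdots).
\end{aligned}
\end{equation}
These are the false theta functions which Lawrence and Zagier \cite{LZ} found in the quantum invariants of that manifold. If $\alpha$ is not unitary, it can again have infinitely many nonzero Stokes coefficients, but the Euler characteristic vanishes for all of them except possibly the first. On an integral homology sphere the first one is reproduced up to sign.

We work with Sasakian metrics, up to scale; these include the locally homogeneous ones. We do not construct a count which is invariant under arbitrary changes of metric.

The left side of \eqref{question} is well understood. It comes from an integral formula of Rozansky and Lawrence \cite{R,LR}, whose resurgent structure is studied in \cite{CG,GMP,AM}. Gukov, Mari\~no and Putrov \cite{GMP} also discuss its relation to Floer's moduli spaces. Gukov and Putrov \cite{GP} compute and categorify the Stokes coefficients of plumbed manifolds using a finite-dimensional model in place of the gauge theory. On the other side, Fintushel and Stern \cite{FS} found the expected dimensions of the instanton moduli spaces, and Austin \cite{Au} studied these spaces for binary polyhedral groups. As far as we know, their Euler characteristics in all instanton numbers have not been computed before, even for the Poincar\'e sphere.

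We compute the Stokes coefficients in Section~\ref{stokes}. In Section~\ref{reduced} a Weitzenb\"ock formula reduces \eqref{KW} to holomorphic equations. Section~\ref{invariant} determines the solutions which are invariant under rotation of the Seifert fibers, and Section~\ref{euler} deduces the theorem. That deduction requires the full moduli space to have finite topological type. This follows from a Kobayashi--Hitchin correspondence, whose proof is deferred to Section~\ref{analysis}. For instantons on cylinders over circle bundles a correspondence of this kind is due to Guo \cite{G}; we need it with a Higgs field, and as a homeomorphism.

\section{The Stokes Coefficients}\label{stokes}

Let $\Sigma$ be $\PP^1$ with orbifold points $z_1,\dots,z_r$ of orders $p_1,\dots,p_r$. Let $N$ be the orbifold line bundle of the divisor $\sum_j(b_j/p_j)z_j$, where $b_j$ is prime to $p_j$. We write
\[
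c=\deg N=\sum_j b_j/p_j,\qquad P=p_1\cdots p_r,
\]
and assume $c>0$. Our manifold $Y$ is the circle bundle of $N^{-1}$. Up to orientation, this is the general rational homology sphere which is Seifert fibered over $S^2$. Its fundamental group is
\[
\langle x_1,\dots,x_r,h\mid h\text{ central},\ x_j^{p_j}h^{b_j}=1,\ x_1\cdots x_r=1\rangle .
\]

If $\alpha:\pi_1(Y)\to\SL(2,\C)$ is irreducible, then $\alpha(h)=\pm1$, each $\alpha(x_j)$ has finite order, and the set $J=\{j:\alpha(x_j)\ne\pm1\}$ has at least three elements. We call $\alpha$ \emph{rigid} if it has exactly three. These are the isolated irreducible flat connections, and for $r=3$ there are no others. By Fricke's theorem, a rigid $\alpha$ is determined up to conjugacy by $\alpha(h)$ and the traces of the $\alpha(x_j)$. From now on $\alpha$ is rigid.

Let $\cN(\alpha)$ be the set of integers $n>0$ such that
\begin{equation}\label{type}
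\alpha(h)=(-1)^n,\qquad \Tr\alpha(x_j)=2\cos(\pi nb_j/p_j)\quad\text{for all }j .
\end{equation}
This set is periodic modulo $2P$. It is nonempty for an integral homology sphere, by the Chinese remainder theorem. If $n\in\cN(\alpha)$, then $p_j$ divides $n$ exactly when $j\notin J$. Put
\begin{equation}\label{dn}
d(n)=1+\sum_j\lfloor nb_j/p_j\rfloor .
\end{equation}
Only three of the numbers $nb_j/p_j$ are not integers, and $nc>0$, so $d(n)\ge-1$.

Now set
\[
F(x)=\frac{\prod_j\sin(\pi x/p_j)}{\sin^{r-2}\pi x},\qquad
Z_\pm(\tau)=\frac1{\sqrt P}\int_{e^{\pm i\epsilon}\R}F(x)\,q^{cx^2/4}\,dx ,
\]
where $q=e^{2\pi i\tau}$, $\tau\in i\R_+$ and $\epsilon>0$ is small. By \cite{R,LR}, the expansion of this integral for large $\tau$ is the contribution of the trivial connection to the $\SU(2)$ invariant of $Y$ at shifted level $\pm\tau$. We have omitted a constant phase and a factor $e^{\mathrm{const}/\tau}$, which do not affect the Stokes coefficients. In the variable $cx^2/4$ the integrals are Laplace transforms, so $Z_\pm$ are the two lateral Borel sums. Since $F$ is even,
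\begin{equation}\label{jump}
Z_--Z_+=\frac{4\pi i}{\sqrt P}\sum_{n>0}\ \Res_{x=n}\ F(x)\,q^{cx^2/4}.
\end{equation}

The poles belonging to $\alpha$ are those at $n\in\cN(\alpha)$. They are simple, with
\[
\pi\Res_{x=n}F=(-1)^{nr}\prod_{j\in J}\sin\frac{\pi n}{p_j}\ \prod_{j\notin J}\frac1{p_j}\cos\frac{\pi n}{p_j}.
\]
We compare this with
\[
(-1)^{d(n)-1}=\prod_{j\in J}\operatorname{sign}\sin\frac{\pi nb_j}{p_j}\ \prod_{j\notin J}\cos\frac{\pi nb_j}{p_j}.
\]
If $n,n'\in\cN(\alpha)$, then $n'\equiv n\pmod 2$ and $n'b_j\equiv\epsilon_jnb_j\pmod{2p_j}$ for some signs $\epsilon_j$. Thus $p_j$ divides the integer $(n'-\epsilon_jn)/2$, that is, $n'\equiv\epsilon_jn\pmod{2p_j}$. On passing from $n$ to $n'$, both displayed expressions are therefore multiplied by $\prod_{j\in J}\epsilon_j$. This proves the following form of the known answer.

\begin{prop}\label{Sprop}
The term of \eqref{jump} with $n\in\cN(\alpha)$ is $i\,S(n)\,q^{cn^2/4}Z_\alpha$, where
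\[
S(n)=(-1)^{d(n)},\qquad
Z_\alpha=\pm\frac4{\sqrt P}\prod_{j\in J}\Big|\sin\frac{\pi n}{p_j}\Big|\prod_{j\notin J}\frac1{p_j},
\]
and $Z_\alpha$, including its sign, depends only on $\alpha$.
\end{prop}

For a unitary connection on a Brieskorn sphere, $|Z_\alpha|$ is half the square root of the Reidemeister torsion \cite{F,R}. This is the usual one-loop normalization, so the $S(n)$ are the Stokes coefficients. The sign of $Z_\alpha$ amounts to an orientation of its thimble, and we fix it by this proposition.

\section{The Weitzenb\"ock Formula and the Reduced Equations}\label{reduced}

\subsection{The Geometry}

Fix any conformal orbifold metric $g_\Sigma$, with area form $\omega_\Sigma$. Choose a Hermitian metric on $N$ whose connection form $\eta$ on $Y$ satisfies $d\eta=\kappa\,\omega_\Sigma$ for a constant $\kappa>0$. We give $Y$ the metric $g_Y=\eta^2+g_\Sigma$. The vector field $\xi$ dual to $\eta$ is Killing.

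Let $y$ be the logarithm of the norm on $N^{-1}$. This identifies $\R\times Y$ with the complement of the zero section, which is a complex surface, and we use the complex orientation. The product metric is Hermitian, with fundamental form $\omega=dy\wedge\eta+\omega_\Sigma$, and $e^{\kappa y}\omega$ is K\"ahler. Up to a positive factor, the K\"ahler Laplacian on functions is
\[
\cP=\partial_y^2+\kappa\,\partial_y+\Delta_Y,\qquad \Delta_Y\le0 .
\]

We remove the orbifold points by passing to a cover. The orbifold group of $\Sigma$ has a torsion-free normal subgroup of finite index. The finitely generated linear group $\alpha(\pi_1Y)$ has a normal subgroup of finite index which omits $-1$. Intersecting their preimages gives a finite Galois cover $\widetilde Y\to Y$, with group $G$, such that $\widetilde Y$ is a circle bundle over a smooth curve $C$ and $\alpha$ is trivial on its fibers.

Let $s$ be the order of $h$ in $G$. Then $\widetilde Y$ is the circle bundle of $M^{-1}$, where $M$ is a $G$-equivariant holomorphic line bundle and $M^s$ is the pullback of $N$. The element $h$ acts trivially on $C$, and on $M$ by a primitive $s$-th root of unity. Since $C\to\Sigma$ has degree $|G|/s$,
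\begin{equation}\label{degM}
\deg M=c\,|G|/s^2 .
\end{equation}
Adding curves $C_0$ at $y=-\infty$ and $C_\infty$ at $y=+\infty$ compactifies $\R\times\widetilde Y$ to a ruled surface $\pi:X\to C$. Their normal bundles are $M^{-1}$ and $M$, and $\cO(C_\infty-C_0)=\pi^*M$.

The connection $\alpha$ descends to a $G$-equivariant flat bundle on $C$. By \cite{H,D1,Co} it has a unique $G$-invariant harmonic metric $H_\alpha$ of determinant one. This defines an equivariant Higgs bundle $(V,\Phi_\alpha)$ with trivial determinant, which is stable with respect to $G$-invariant subbundles. We have $\Phi_\alpha=0$ exactly when $\alpha$ is unitary. Pulling back, we obtain a $y$-independent solution $(A_\alpha,\phi_\alpha)$ of \eqref{KW} on $\R\times Y$ with $\phi_\alpha(\xi)=0$.

By a \emph{flow line} we mean a solution of \eqref{KW} which, in suitable gauges on the two ends, converges exponentially to $(A_\alpha,\phi_\alpha)$ as $y\to-\infty$ and to $(0,0)$ as $y\to+\infty$. This means that for some $\delta>0$ and all $l$, the $l$-th derivatives of the difference are bounded by $B_le^{-\delta|y|}$. Its instanton number is
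\[
k=\frac1{8\pi^2}\int_{\R\times Y}\Tr F_{A+i\phi}\wedge F_{A+i\phi}.
\]
We let $\cM_k(\alpha)$ be the space of such flow lines modulo gauge. A sequence converges if it has representatives which converge in $C^\infty_{\rm loc}$ with uniform $\delta$ and $B_l$. Centering the density $|F_{A+i\phi}|^2$ splits off a factor $\R$, so dividing by translations would not change the Euler characteristic.

For unitary $\alpha$, let $\cI_k(\alpha)$ be the subspace where $\phi=0$. Both limits are nondegenerate, so by the decay theory in \cite[Chapter 4]{D3} this is the usual moduli space of finite energy instantons.

\subsection{Decoupling}

Take the divergence of the second equation in \eqref{KW}. Commuting derivatives and using the third equation leaves a curvature term involving only $F_A^+$, which the first equation eliminates. The result is the familiar Weitzenb\"ock formula \cite{KW}
\begin{equation}\label{weitz}
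\nabla_A^*\nabla_A\phi+\Ric(\phi)-\sum_i[\phi_i,[\phi_i,\phi]]=0 .
\end{equation}
The component $\phi_y$ along the parallel field $\partial_y$ satisfies an equation of its own, a fact used in \cite[\S4.1]{MW} and \cite[Lemma 2.2]{T}. It shows that $|\phi_y|^2$ is subharmonic. This function decays at both ends, so $\phi_y=0$.

The field $\xi$ is not parallel, but $\psi=\phi(\xi)$ decouples as well. Let $e_2,e_3$ be an oriented horizontal orthonormal frame. Since $\nabla^*\nabla\xi=\Ric(\xi)$ and $\nabla\eta=\frac12\kappa\,\omega_\Sigma$, the Ricci terms cancel when we contract \eqref{weitz} with $\xi$:
\[
\nabla_A^*\nabla_A\psi+\kappa\,(d_A\phi)(e_2,e_3)-\sum_i[\phi_i,[\phi_i,\psi]]=0 .
\]
Self-duality of $d_A\phi$ gives $(d_A\phi)(e_2,e_3)=(d_A\phi)(\partial_y,\xi)=\nabla_y\psi$. Hence
\[
(\partial_y^2-\kappa\,\partial_y+\Delta_Y)|\psi|^2\ge0,
\]
and the maximum principle gives $\psi=0$.

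We can now write $i\phi=\Phi+\Phi^*$, where $\Phi=f\,dz$ and $z$ is a local holomorphic coordinate on the base. By what we have just shown, $d_A\phi$ has no component along $\omega$. Being self-dual, it has no $(1,1)$ part at all. Write $\bar\partial_Af=f_1\,(dy-i\eta)+f_2\,d\bar z$. The vanishing of the $(1,1)$ part says that $f_1=0$ and $f_2=f_2^*$, while $d_A^*\phi=0$ says that $f_2=-f_2^*$. Finally $-\phi\wedge\phi=[\Phi,\Phi^*]$ has type $(1,1)$. We conclude:

\begin{prop}\label{decouple}
For flow lines, \eqref{KW} is equivalent to the conditions that $i\phi=\Phi+\Phi^*$ with $\Phi$ a multiple of $dz$, and
\begin{equation}\label{HS}
F_A^{0,2}=0,\qquad\bar\partial_A\Phi=0,\qquad i\Lambda_\omega(F_A+[\Phi,\Phi^*])=0 .
\end{equation}
\end{prop}

\subsection{The Holomorphic Data}

Let $\cH_k$ be the set of isomorphism classes of $G$-equivariant quadruples $(E,\Phi,\iota_0,\iota_\infty)$ of the following kind. The first entry is a holomorphic rank two bundle on $X$ with trivial determinant and $c_2(E)=k|G|$. The second is a traceless holomorphic section of $\operatorname{End}E\otimes\pi^*K_C$. The last two are isomorphisms
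\[
\iota_0:(E,\Phi)|_{C_0}\to(V,\Phi_\alpha),\qquad \iota_\infty:(E,\Phi)|_{C_\infty}\to(\cO^2,0),
\]
which induce the same trivialization of $\det E$. Here $\cO^2$ has the trivial linearization.

This set is a quasi-projective variety, possibly reducible, with a universal family. Indeed, Bruzzo and Markushevich \cite[Theorem 3.1]{BM} prove that torsion-free sheaves with fixed Chern classes on a smooth projective surface, trivialized along a smooth connected big and nef curve, have a quasi-projective fine moduli space. This applies to $C_\infty$. Such framed bundles have no nontrivial automorphisms, so the equivariant ones form the fixed locus of $G$ in the locally free part. The choices of $\Phi$ and $\iota_0$ form an affine scheme of finite type over that locus.

The group $\SL(2,\C)$ acts on $\cH_k$ by changing $\iota_\infty$, and $\C^*$ acts by scaling the fibers of $X$. The subgroup $\SU(2)$ acts freely. To see this, note that an automorphism of $E$ has constant eigenvalues. If it is the identity on $C_0$, it is unipotent, and if it is also unitary on $C_\infty$, it is the identity there.

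\begin{prop}\label{KH}
There is a homeomorphism $\cM_k(\alpha)\cong\cH_k/\SU(2)$. It takes $\cI_k(\alpha)$ to the locus $\Phi=0$. The action of $\C^*$ corresponds to translation in $y$ and rotation of the Seifert fibers.
\end{prop}

We assume this for now. Its proof in Section~\ref{analysis} does not use the intervening sections.

\section{Invariant Solutions}\label{invariant}

We next find the fixed points of $S^1\subset\C^*$. They are described by line subbundles of $V$, in the same way that Atiyah \cite{At} described circle-invariant instantons on $S^4$ by rational maps.

\subsection{Line Subbundles}

Suppose that the class of $e=(E,\Phi,\iota_0,\iota_\infty)$ is fixed. Since $\SU(2)$ acts freely, there is a unique continuous homomorphism $\lambda:S^1\to\SU(2)$ with $u\cdot e=\lambda(u)\cdot e$. After conjugation, $\lambda$ is diagonal with weights $\pm m$, where $m\ge0$. The equation is algebraic, so it holds for all $u\in\C^*$. As $e$ has no nontrivial automorphisms, $E$ becomes a $\C^*$-equivariant bundle and $\Phi$ is invariant. The action is trivial over $C_0$ and has weights $\pm m$ over $C_\infty$.

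An equivariant bundle on $\PP^1$ is a sum of equivariant line bundles, so $E$ is $\cO(m)\oplus\cO(-m)$ on each fiber. Each vector of $V$ extends uniquely to an invariant section on its fiber away from $C_\infty$. This identifies $(E,\Phi)$ with $\pi^*(V,\Phi_\alpha)$ on $X\setminus C_\infty$. If $m=0$ the identification holds on all of $X$ and $\alpha$ is trivial. Thus $m>0$. The vectors whose extensions have a zero at $C_\infty$, rather than a pole, form a line subbundle $L\subset V$, and
\begin{equation}\label{hecke}
E=\pi^*L(mC_\infty)+\pi^*V(-mC_\infty)\ \subset\ \pi^*V(mC_\infty).
\end{equation}

Conversely, \eqref{hecke} defines an equivariant bundle for any $G$-invariant $L$. Its weight spaces over $C_\infty$ are $L\otimes M^m$ and its dual. A diagonal framing $\iota_\infty$ is therefore the same as a nowhere vanishing $G$-invariant section $\sigma$ of $L\otimes M^m\subset V\otimes M^m$. The field $\pi^*\Phi_\alpha$ is regular on $E$ exactly when $\Phi_\alpha$ preserves $L$. It then vanishes on $C_\infty$ exactly when $\Phi_\alpha\sigma=0$.

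Both constructions work in families, and the centralizer of $\lambda$ rotates $\sigma$ by a phase. Hence the fixed points of weight $m$ form a space homeomorphic to $\R\times Q$, where
\begin{equation}\label{Q}
Q=\{\sigma\in H^0(C,V\otimes M^m)^G:\ \sigma\text{ is nowhere zero},\ \Phi_\alpha\sigma=0\}/\C^* .
\end{equation}
The bundle \eqref{hecke} is an extension of $\cO(-mC_0)$ by $\pi^*L(mC_\infty)\cong\cO(mC_0)$, so $c_2(E)=m^2\deg M$.

If $\sigma$ exists, $h$ must act trivially on $V\otimes M^m$. Equivalently, $n=2m/s$ is an integer and $\alpha(h)=(-1)^n$. Every $n$ of this parity comes from an integer $m$, since $s$ is even when $\alpha(h)=-1$. By \eqref{degM},
\[
k=cn^2/4 .
\]
For such $n$, the bundle $V\otimes M^m$ descends to an orbifold bundle $W_n$ on $\Sigma$ with determinant $N^n$.

To find its isotropy at $z_j$, take a uniformizing coordinate $\zeta$ and a fiber coordinate $v$ on $N^{-1}$. The loop $x_j$ acts on the local universal cover by
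\[
(\zeta,\log v)\mapsto(e^{2\pi i/p_j}\zeta,\ \log v-2\pi ib_j/p_j).
\]
A section of $W_n$ is an equivariant expression $f(\zeta)\,v^{n/2}$, so its value at $\zeta=0$ must be fixed by $e^{\pi inb_j/p_j}\alpha(x_j)$. This matrix has eigenvalue $1$ precisely when the trace condition in \eqref{type} holds. Its other eigenvalue is then $e^{2\pi inb_j/p_j}$. Writing $Q_n$ for \eqref{Q}, we have proved:

\begin{prop}\label{fixed}
The fixed set of $S^1$ in $\cM_k(\alpha)$ is empty unless $k=cn^2/4$ with $n\in\cN(\alpha)$. In that case it is homeomorphic to $\R\times Q_n$.
\end{prop}

\subsection{The Non-Unitary Case}

If $\Phi_\alpha\ne0$, then $L$ must be its kernel, so $Q_n$ has at most one point. To decide when it has one, observe that the invariant local sections of $M^{2m}$ form the sheaf $\cO(d(n)-1)$ on $\PP^1$. For $n\in\cN(\alpha)$, Serre duality and the bound $d(n)\ge-1$ give
\begin{equation}\label{serre}
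H^0(C,M^{-2m}\otimes K_C)^G\ne0\iff d(n)=-1 .
\end{equation}

If $\Phi_\alpha\neq0$ and $Q_n$ is nonempty, then $\Phi_\alpha$ induces a nonzero map $M^m\to M^{-m}\otimes K_C$, so $d(n)=-1$. Conversely, let $\alpha$ be any rigid connection and suppose that $n\in\cN(\alpha)$ has $d(n)=-1$. A section as in \eqref{serre} makes $M^m\oplus M^{-m}$ a stable equivariant Higgs bundle. By \cite{H} it corresponds to a non-unitary flat connection on $Y$. The isotropy computation above shows that this connection satisfies \eqref{type}, so it is $\alpha$. Hence $\alpha$ is not unitary and $Q_n$ is a point.

Such an $n$ is the least element of $\cN(\alpha)$. Indeed, write $nb_j/p_j=l_j-\delta_j$ with $l_j\in\mathbb Z$ and $0\le\delta_j<1$. Then $\sum l_j=1$ and $nc=1-\sum\delta_j>0$. For any $n'\in\cN(\alpha)$ we have $n'b_j/p_j\equiv\pm(l_j-\delta_j)\pmod2$. The positive number $n'c$ thus lies within $\sum\delta_j$ of an odd integer, and so $n'c\ge nc$.

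Finally, such an $n$ exists if $Y$ is an integral homology sphere and $\Phi_\alpha\ne0$. The quadratic differential $\Tr\Phi_\alpha^2$ descends to $\PP^1$ with at most simple poles. It is regular at $z_j$ for $j\notin J$, since the isotropy acts there by scalars. With only three possible poles it must vanish. Thus $\Phi_\alpha$ has a kernel $L$, of negative degree by stability. Either $L$ or $L\otimes M^{s/2}$ descends to $\Sigma$. Since the $p_j$ are pairwise coprime and $c=1/P$, every orbifold line bundle on $\Sigma$ is a power of $N$. Therefore $L\cong M^{-m}$ for some $m>0$, which gives a point of $Q_n$. We record these conclusions.

\begin{prop}\label{nonunitary}
Let $n\in\cN(\alpha)$. If $\alpha$ is unitary, then $d(n)\ge0$. If $\alpha$ is not unitary, then $Q_n$ is a point when $d(n)=-1$ and is empty otherwise. The equality $d(n)=-1$ can hold only for $n=\min\cN(\alpha)$. It does hold there if $\alpha$ is not unitary and $Y$ is an integral homology sphere.
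\end{prop}

\subsection{The Unitary Case}

Now suppose that $\Phi_\alpha=0$, let $n\in\cN(\alpha)$, and put $d=d(n)\ge0$. The invariant local sections of $W_n$ form an ordinary rank two bundle $U$ on $\PP^1$, of degree
\[
nc-\sum_j\big(nb_j/p_j-\lfloor nb_j/p_j\rfloor\big)=d-1 .
\]
For $j\in J$, such a section has the form $(f_1(z),\zeta^lf_2(z))$ in an eigenbasis of the isotropy, where $z=\zeta^{p_j}$ and $0<l<p_j$. It vanishes at $\zeta=0$ exactly when its value in the fiber of $U$ lies on the line $F_j=\{f_1=0\}$. Thus $Q_n$ is the projectivized set of nowhere vanishing sections of $U$ which avoid the three lines $F_j$.

For $I\subset J$, let $U_I\subset U$ be the sheaf of sections with value in $F_j$ for each $j\in I$. It has degree $d-1-|I|$. We claim that if $U_I\cong\cO(a)\oplus\cO(a')$, then $|a-a'|\le1$. The bundle $U_I$ also carries three distinguished lines, namely $F_j$ for $j\notin I$ and the image of $U(-z_j)$ for $j\in I$. Its endomorphisms preserving these lines are exactly the endomorphisms of $W_n$, which are scalars by stability. If $|a-a'|\ge2$, the traceless endomorphisms of $U_I$ form a space of dimension at least four, and preserving the lines imposes only three conditions. This proves the claim. It follows that for every $i$,
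\[
h^0(U_I(-i))=\max(0,\ d+1-2i-|I|).
\]

Let $e_i$ be the Euler characteristic of the projectivized set of sections of $U(-i)$ which avoid the three lines. Let $e_i'$ be that of its subset of nowhere vanishing sections. Euler characteristics of complex varieties are additive, and $\chi(\PP^{l-1})=l$. Inclusion and exclusion therefore give
\[
e_i=\sum_{l=0}^3(-1)^l\binom3l\max(0,\ d+1-2i-l)=
\begin{cases}1,&d=2i,\\-1,&d=2i+1,\\0,&\text{otherwise.}\end{cases}
\]

To remove the zeros we use the standard stratification by the divisor of a section. This divisor is supported on $\PP^1$ minus three points. The generating function for the Euler characteristics of the symmetric powers of that curve is $1-T$. Hence $e_i=e_i'-e_{i+1}'$, and $e_0'=\sum_{i\ge0}e_i$. We obtain:

\begin{prop}\label{unitary}
If $\alpha$ is unitary and $n\in\cN(\alpha)$, then $\chi(Q_n)=(-1)^{d(n)}$.
\end{prop}

For instance, $Q_n$ is a point when $d=0$ and a thrice-punctured sphere when $d=1$.

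\section{Euler Characteristic}\label{euler}

We can now compare the two sides of \eqref{question}.

\begin{theorem}\label{main}
Let $Y$ be a Seifert manifold as in Section~\ref{stokes}, with any of the metrics of Section~\ref{reduced}. Let $\alpha$ be a rigid irreducible flat $\SL(2,\C)$ connection. Then each $\cM_k(\alpha)$ is homeomorphic to a semialgebraic set, and the following hold.

\smallskip
\noindent{\rm(1)} If $\alpha$ is unitary, then $\cM_k(\alpha)$ deformation retracts onto the instanton moduli space $\cI_k(\alpha)$, and
\[
\sum_k\chi(\cM_k(\alpha))\,q^k=\sum_{n\in\cN(\alpha)}S(n)\,q^{cn^2/4},
\]
where the $S(n)$ are the Stokes coefficients of Proposition~\ref{Sprop}.

\smallskip
\noindent{\rm(2)} If $\alpha$ is not unitary, then $\chi(\cM_k(\alpha))=0$ for all $k$, with at most one exception. The exception occurs when $n=\min\cN(\alpha)$ has $d(n)=-1$, and then $\chi(\cM_{cn^2/4}(\alpha))=1=|S(n)|$. It always occurs if $Y$ is an integral homology sphere.
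\end{theorem}

\begin{proof}
The variety $\cH_k$ is a real semialgebraic set on which $\SU(2)\times S^1$ acts semialgebraically. The quotient of a semialgebraic set by a closed, proper, semialgebraic equivalence relation is semialgebraic \cite{Bru}. By Proposition~\ref{KH}, both $\cM=\cM_k(\alpha)$ and $\cM/S^1$ are therefore semialgebraic, and so is the fixed set $\mathcal F$. Consequently all groups in the rational Gysin sequence
\[
\cdots\to H^i(\cM/S^1,\mathcal F)\to H^i(\cM,\mathcal F)\to H^{i-1}(\cM/S^1,\mathcal F)\to\cdots
\]
of the circle action \cite[\S III.10]{Bre} are finite-dimensional, and almost all vanish. It follows that $\chi(\cM,\mathcal F)=0$, so $\chi(\cM)=\chi(\mathcal F)$. Propositions~\ref{fixed}, \ref{nonunitary} and \ref{unitary} compute this number. When $\Phi_\alpha=0$, scaling $\Phi$ to zero preserves $\cH_k$ and commutes with $\SU(2)$, which gives the retraction.
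\end{proof}

When the fundamental group is finite, the theorem accounts for every term in \eqref{jump}.

\begin{cor}
Let $Y$ be a spherical space form, oriented as above. Then
\[
Z_--Z_+=i\sum_\alpha Z_\alpha\sum_k\chi(\cI_k(\alpha))\,q^k,
\]
where $\alpha$ runs over the irreducible flat $\SU(2)$ connections with $\cN(\alpha)\neq\emptyset$. For the other irreducible connections all the Euler characteristics vanish. For the round metric, $\cM_k(\alpha)=\cI_k(\alpha)$.
\end{cor}

\begin{proof}
For a lens space both sides are zero, so we may take $r=3$. If $n$ is a pole of $F$, no $p_j$ divides $n$. Put $a_j=e^{\pi inb_j/p_j}\ne\pm1$, and define a representation by
\[
h\mapsto(-1)^n,\qquad
x_1\mapsto\begin{pmatrix}a_1&1\\0&a_1^{-1}\end{pmatrix},\qquad
x_2\mapsto\begin{pmatrix}a_2&0\\v&a_2^{-1}\end{pmatrix},
\]
choosing $v$ so that $x_1x_2$ has trace $a_3+a_3^{-1}$. Its image is finite and nonabelian, so it is unitary and irreducible. Thus every positive pole lies in exactly one $\cN(\alpha)$, and the formula follows. For the round metric $\Ric\ge0$, so \eqref{weitz} and the maximum principle give $\phi=0$.
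\end{proof}

For the Poincar\'e sphere, $c=-\frac12+\frac13+\frac15=\frac1{30}$. The two sets $\cN(\alpha)$ consist of the positive integers congruent to $1,11,19,29$ and to $7,13,17,23$ modulo $30$. On both, $d(n)=\lfloor n/30\rfloor$. This gives \eqref{LZ}.

For $\Sigma(2,3,7)$, $c=\frac12-\frac13-\frac17=\frac1{42}$, and there are three irreducible flat connections. Two are unitary, with $\min\cN(\alpha)=5$ and $11$, and \eqref{question} holds for them at every $k$. The third has $\cN(\alpha)=\{1,13,29,41,\dots\}$ and $d(1)=-1$. Here \eqref{question} first fails in absolute value at $k=169/168$, where the Stokes coefficient is $1$ and the Euler characteristic is $0$.

\section{Analysis of the Reduced Equations}\label{analysis}

It remains to prove Proposition~\ref{KH}. We first extend a flow line across $C_0$ and $C_\infty$. We then solve the last equation of \eqref{HS} by Donaldson's method of exhaustion \cite{D2}, and finally prove uniqueness and continuity. The letters $B,B'$ denote constants.

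\subsection{Extension Across the Ends}

Pull a flow line back to $\R\times\widetilde Y$. On the negative end, the given gauge identifies the bundle with $\pi^*V$. Over a disc in $C$, choose a coordinate $z$, a holomorphic frame of $V$, and a holomorphic fiber coordinate $w$. Then $|w|$ is comparable to $e^{y/s}$, and
\[
\bar\partial_A=\bar\partial+\mu\,\frac{d\bar w}{\bar w}+\nu\,d\bar z .
\]
The matrices $\mu,\nu$ and all their derivatives in the $z$-plane are $O(|w|^\epsilon)$ for some $0<\epsilon<1$. Consider the integral equation
\begin{equation}\label{cauchy}
u(z,w)=1-\frac1\pi\int_{|v|<\rho}\Big(\frac1{w-v}+\frac1v\Big)\frac{\mu(z,v)\,u(z,v)}{\bar v}\,d^2v .
\end{equation}
By scaling,
\[
\int_\C\frac{|w|\,|v|^{\epsilon-2}}{|w-v|}\,d^2v=B|w|^\epsilon .
\]
So for small $\rho$, equation \eqref{cauchy} can be solved by contraction in the supremum norm. The solution is smooth for $w\ne0$ and satisfies $\partial_{\bar w}u=-\mu u/\bar w$. Moreover $u-1$ and its derivatives in the $z$-plane are $O(|w|^\epsilon)$.

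In the frame $u$ we have $\bar\partial_A=\bar\partial+\nu'\,d\bar z$, where $\nu'=u^{-1}(\partial_{\bar z}u+\nu u)=O(|w|^\epsilon)$. The equation $F_A^{0,2}=0$ says that $\nu'$ is holomorphic in $w$. By Cauchy's formula it extends smoothly to $w=0$, where it vanishes. The holomorphic bundle therefore extends across $w=0$, with restriction $V$.

The sections of this extension are exactly the bounded holomorphic sections. Hence the local extensions patch and are $G$-equivariant. The field $\Phi$ is bounded, so it extends, with restriction $\Phi_\alpha$. The same argument applies at $C_\infty$. We obtain a quadruple $(E,\Phi,\iota_0,\iota_\infty)$, on which the metric of the flow line extends continuously to $X$.

Two admissible gauges on an end differ by a transformation which converges exponentially to an automorphism of the limit. This automorphism is $\pm1$ at $-\infty$ and an element of $\SU(2)$ at $+\infty$. The quadruple is thus well defined modulo $\SU(2)$.

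\subsection{Existence and Decay}

Conversely, start from a point of $\cH_k$. For a metric $H$ on $E$, write $\cK(H)=i\Lambda_\omega(F_H+[\Phi,\Phi^{*_H}])$. Choose a smooth $G$-invariant metric $H_0$ on $E$ over $X$, of determinant one, which restricts to $H_\alpha$ on $C_0$ and to the standard metric on $C_\infty$. It defines a pair $(A_0,\phi_0)$ which is smooth on $X$.

In a radial gauge near either curve, the difference between this pair and its limit is a smooth form whose pullback to the curve vanishes. On the cylinder it is therefore $O(e^{-|y|/s})$ with all derivatives, and so is $\cK(H_0)$. Since $G$ acts freely on the cylinder, we may work on $\R\times Y$.

The Dirichlet problem for $\cK(H)=0$ has a unique solution for any Higgs bundle on a compact K\"ahler manifold with nonempty boundary. This is proved in \cite{D2} for $\Phi=0$ and in \cite[Theorem 5.1]{ZZZ} in general. Let $H_R$ be the solution on $|y|\le R$ with boundary value $H_0$, and put $\gamma=H_0^{-1}H_R$. Taking the trace of the equation shows that $\det\gamma=1$. Simpson's identities \cite[Lemma 3.1]{S} give
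\begin{equation}\label{simpson}
\cP\log\Tr\gamma\ge-B|\cK(H_0)|,\qquad
\cP\Tr\gamma\ge B^{-1}\big|(D''\gamma)\gamma^{-1/2}\big|^2-B|\cK(H_0)|\Tr\gamma,
\end{equation}
where $D''\gamma=\bar\partial\gamma+[\Phi,\gamma]$.

Because $\kappa>0$, there is a bounded barrier:
\[
\beta(y)=\int_y^\infty e^{-\kappa y'}\int_{-\infty}^{y'}e^{\kappa y''-|y''|/s}\,dy''\,dy',\qquad \cP\beta=-e^{-|y|/s}.
\]
It is positive and decays exponentially as $y\to+\infty$. The maximum principle gives
\begin{equation}\label{C0}
0\le\log\tfrac12\Tr\gamma\le B\beta,
\end{equation}
uniformly in $R$.

We now use the interior estimate of Bando and Siu \cite[Proposition 1]{BS}, see also \cite[Appendix C]{JW}. It states that bounds for $\log\gamma$ and for $\Lambda F_H$ imply interior $W^{2,p}$ bounds for $\gamma$, for every finite $p$. Here $\Lambda F_{H_R}=-\Lambda[\Phi,\Phi^{*}]$ is bounded by \eqref{C0}, and the background has bounded geometry on the cylinder. Together with Schauder estimates, this bounds every derivative of $\gamma$ on $|y|\le R-1$, uniformly in $y$ and $R$. A subsequence therefore converges to a solution $H=H_0\gamma$ on the whole cylinder with the same bounds.

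By \eqref{C0}, $\gamma\to1$ exponentially at the positive end. At the negative end we must use the irreducibility of $\alpha$. Since $\gamma$ is self-adjoint, $|D''\gamma|^2$ controls $|\nabla_{A_0}\gamma|^2+|[\phi_0,\gamma]|^2$. No nonzero traceless endomorphism on $Y$ is $A_\alpha$-parallel and commutes with $\phi_\alpha$. Thus on slices with $y\le y_0\ll0$, the traceless part $\gamma^\circ$ satisfies
\[
\int_Y|D''\gamma|^2\ge B^{-1}\int_Y|\gamma^\circ|^2\ge B^{-1}\int_Y(\Tr\gamma-2).
\]
Put $f(y)=\int_Y(\Tr\gamma-2)$. This function is bounded and nonnegative. By \eqref{simpson}, there is $\lambda_0>0$ such that
\[
f''+\kappa f'-\lambda_0f\ge-Be^{y/s}\qquad(y\le y_0).
\]
Choose $0<\delta\le1/s$ with $\delta^2+\kappa\delta<\lambda_0$. For large $B'$ and every $a>0$, the function $B'e^{\delta y}+ae^{-\delta y}$ is a supersolution which exceeds $f$ at $y_0$ and near $-\infty$. Letting $a\to0$ gives $f\le B'e^{\delta y}$.

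Interpolating with the uniform bounds on higher derivatives, we see that $\gamma-1$ and all its derivatives decay at a common exponential rate at both ends. Conjugating by $\gamma^{1/2}$, we obtain a flow line which differs from $(A_0,\phi_0)$ by exponentially decaying terms. Its instanton number equals that of the smooth connection $A_0+i\phi_0$ on $X$, namely $c_2(E)/|G|=k$. Extending this flow line across the ends recovers the given quadruple.

\subsection{Uniqueness and Continuity}

Suppose two flow lines give the same quadruple modulo $\SU(2)$. They are then described by two metrics $H,H'$ on one Higgs bundle, both continuous on $X$ and of determinant one, and equal on $C_\infty$. The function $f=\Tr(H^{-1}H')-2$ is nonnegative and bounded, and tends to zero as $y\to+\infty$. By \eqref{simpson}, $\cP f\ge0$. Since $\cP e^{-\kappa y}=0$, the maximum principle gives $f\le ae^{-\kappa y}$ for every $a>0$. Hence $H=H'$.

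In particular, every flow line is the one constructed above from its quadruple, so its instanton number is $c_2(E)/|G|$. We now have a bijection $\cM_k(\alpha)\to\cH_k/\SU(2)$. By construction it respects the symmetries and the condition $\phi=0$.

Suppose that a sequence converges in $\cH_k$. Trivializing the universal family smoothly, we may assume that the $\bar\partial$-operators, Higgs fields and framings converge in $C^\infty(X)$. We choose the metrics $H_0$ to converge as well. All constants in the preceding subsection are then uniform. Every subsequence of the corresponding flow lines thus has a further subsequence which converges with uniform decay. By uniqueness, its limit is the flow line of the limiting quadruple.

Conversely, suppose that a sequence converges in $\cM_k(\alpha)$. After passing to a subsequence, the gauges on the ends converge. After decreasing $\epsilon$, the coefficients $\mu,\nu$ then converge in the norms weighted by $|w|^{-\epsilon}$, and so do the solutions of \eqref{cauchy}. In the resulting frames, the matrices $\nu'$, the Higgs fields and the transition functions between adjacent discs are holomorphic in $w$. They converge smoothly away from $w=0$, and therefore also across it, by Cauchy's formula. So the bundles $E_i$ can be identified smoothly in such a way that the quadruples converge in $C^\infty(X)$.

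This implies convergence in $\cH_k$. Indeed, twist by a line bundle ample enough that the limit is globally generated and has no higher cohomology. By elliptic theory, the spaces of holomorphic sections then have constant dimension for large $i$ and admit convergent bases. These bases give a convergent sequence in a Quot scheme, with convergent framings and Higgs fields, and the classifying map to the moduli space is continuous. Since the argument applies to every subsequence, the original sequence converges in $\cH_k/\SU(2)$.

This completes the proof of Proposition~\ref{KH}, and with it the proof of Theorem~\ref{main}.

\end{document}
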